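\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\SW}{\mathcal{SW}}

\title[Exotic 4-manifolds near the BMY line]{Exotic symplectic 4-manifolds at bounded distance from the Bogomolov--Miyaoka--Yau line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finitely presented group $G$ we find a constant $C$ such that each pair of integers with $C\leq c_1^2\leq 9\chi_h-C$ is realized by infinitely many homeomorphic, pairwise non-diffeomorphic minimal symplectic $4$-manifolds with fundamental group $G$. We also determine their homeomorphism types. For residually finite groups of the form $H\rtimes\Z_2$, such as the infinite dihedral group, we obtain irreducible exotic structures in the same range for both parities of $b_2^+$.
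\end{abstract}

\maketitle

\section{Introduction}

The geography problem asks which values of $(b_2^+,b_2^-)$ occur for irreducible, or minimal symplectic, $4$-manifolds with a given fundamental group. It is usually phrased in terms of
\[
\chi_h=\frac{e+\sigma}{4},\qquad c_1^2=2e+3\sigma,
\]
where $e$ is the Euler characteristic and $\sigma$ the signature. A minimal symplectic manifold with $b_2^+>1$ has $c_1^2\geq0$ \cite{TaubesGr}, and it is conjectured to satisfy the Bogomolov--Miyaoka--Yau (BMY) inequality $c_1^2\leq 9\chi_h$. In this paper we fill the region between these two lines, up to a bounded error, for every fundamental group.

All manifolds are smooth, and all $4$-manifolds are oriented. For a closed connected $4$-manifold $N$ we write
\[
N_{a,b}=N\,\#\,a\,\CP\,\#\,b\,\CPb .
\]

\begin{theorem}\label{thm:simply}
There is a constant $C$ with the following property. If $a$ is odd and
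\begin{equation}\label{eq:region}
\frac a2+C\;\leq\; b\;\leq\; 5a-C,
\end{equation}
then $a\,\CP\,\#\,b\,\CPb$ admits infinitely many pairwise non-diffeomorphic smooth structures that are irreducible and symplectic.
\end{theorem}

Here $c_1^2=5a-b+4$ and $9\chi_h-c_1^2=b-\frac a2+\frac12$. So, up to changing the constant, \eqref{eq:region} says that $C\leq c_1^2\leq 9\chi_h-C$. In particular, every signature $\sigma\geq0$ occurs for every $\chi_h\geq\sigma+C$. The BMY inequality would force $\chi_h\geq\sigma$, so if the conjecture is true, only the value of $C$ can be improved.

\begin{theorem}\label{thm:group}
Let $N$ be a closed connected $4$-manifold with fundamental group $G$, whose fundamental class maps to zero in $H_4(G;\Z)$. There is a constant $C=C(N)$ such that the following hold for all integers $a,b$ satisfying \eqref{eq:region}.
\begin{enumerate}
\item If $b_2^+(N_{a,b})-b_1(N_{a,b})$ is odd, then $N_{a,b}$ admits infinitely many pairwise non-diffeomorphic minimal symplectic smooth structures.
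\item If $b_2^+(N_{a,b})-b_1(N_{a,b})$ is even and $G$ is a semidirect product $H\rtimes\Z_2$, then $N_{a,b}$ admits infinitely many pairwise non-diffeomorphic smooth structures, each of which has a minimal symplectic double cover.
\end{enumerate}
If $G$ is residually finite, all these smooth structures are irreducible.
\end{theorem}

Every finitely presented group is the fundamental group of such an $N$: take the boundary of a regular neighborhood of a presentation complex in $\R^5$. The parity condition in (1) is necessary for the existence of a symplectic form. Part (2) applies, for example, to all non-trivial Coxeter groups. For the infinite dihedral group $D_\infty=\Z\rtimes\Z_2$ the condition on the fundamental class is empty, and we obtain the following.

\begin{corollary}\label{cor:dihedral}
Let $N$ be any closed connected $4$-manifold with fundamental group $D_\infty$. There is a constant $C$ such that $N_{a,b}$ admits infinitely many irreducible smooth structures whenever $a\leq 5b-C$ and $b\leq 5a-C$.
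\end{corollary}

For simply connected manifolds, the region of negative signature is well understood \cite{Gompf,ABBKP}, including the strip $0\leq c_1^2<C$ that we leave out. Signature zero was treated in \cite{BH,Baykur}. Positive signature is harder. Simply connected examples whose slope $c_1^2/\chi_h$ tends to $9$ were found by Stipsicz \cite{Stipsicz} and Niepel \cite{Niepel}, and among complex surfaces by Roulleau and Urz\'ua \cite{RU}. Larger parts of the region were filled in \cite{AHP,ASY}, and \cite{FHP} treats spin manifolds. In all the simply connected families known to us, the distance $9\chi_h-c_1^2$ from the BMY line tends to infinity with $\chi_h$.

Gompf \cite{Gompf} realized every finitely presented group by a symplectic $4$-manifold, and J.~Park \cite{Park} studied the corresponding geography. Exotic structures with even $b_2^+$ can be detected on a double cover, as in \cite{LLP,BSS}. Tagliente \cite{Tagliente} used this method for $D_\infty$. He obtained infinite exotic families for all $b_2^\pm\geq12$, which are irreducible when the signature is zero. Ladu and Tagliente \cite{LT} treated several finite groups of even order. Part (2) of Theorem \ref{thm:group} builds on their use of free anti-symplectic involutions.

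We do not compute the constant $C$, so our results say nothing about small manifolds, and they do not contain the smallest examples of \cite{Tagliente}. We also do not address the spin case, or the BMY inequality itself.

\subsection*{Idea of the proof}
The Cartwright--Steger surface lies on the BMY line and is a Lefschetz fibration over a torus. This surface and its covers have been used in geography before \cite{ASY,APSY}, and the difficulty is to kill the fundamental group without moving far from the line.

We cut the surface along the preimage of a circle in the base, stack $n$ copies of the resulting cobordism, and close the two ends with Lefschetz fibrations over the disc. Caps of this kind are standard \cite{AO,Eliashberg}. The point is that the ends do not depend on $n$, so the same two caps work for all $n$. They turn the base into a sphere and kill the fundamental group of the fiber, at a cost that is independent of $n$. Sums along tori then fill the rest of the region, and one more sum, with a fixed manifold, prescribes the fundamental group and the parity.

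\subsection*{Organization}
Section \ref{sec:basics} collects the results that we quote. In Section \ref{sec:blocks} we construct the simply connected pieces. In Section \ref{sec:general} we attach them to a given manifold and produce infinite exotic families. In Section \ref{sec:proofs} we construct the manifold that carries the fundamental group, and prove the statements above.

\section{Basics}\label{sec:basics}

A closed $4$-manifold is \emph{minimal} if it contains no smoothly embedded sphere of square $-1$. For symplectic manifolds, this is equivalent to the absence of symplectic spheres of square $-1$ \cite{TaubesGr,Li}. A manifold is \emph{irreducible} if in each connected sum decomposition one summand is a homotopy sphere.

\subsection{Symplectic sums}\label{sub:sums}
For $i=1,2$, let $S_i\subset X_i$ be closed connected symplectic surfaces of genus $g\geq1$ and square zero. After rescaling the form on $X_2$ they have the same area, and the normal connected sum $X=X_1\#_{S_1=S_2}X_2$ is symplectic. Its form agrees with the given ones outside small neighborhoods of the $S_i$, and it is a product on a neck $S_1\times S^1\times(-\varepsilon,\varepsilon)$ \cite{Gompf}. We have
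\begin{equation}\label{eq:additive}
\sigma(X)=\sigma(X_1)+\sigma(X_2),\qquad e(X)=e(X_1)+e(X_2)+4(g-1).
\end{equation}
In particular, $\chi_h$ and $c_1^2$ are additive under sums along tori. If $X_2-S_2$ is simply connected, Van Kampen's theorem gives
\begin{equation}\label{eq:pi1}
\pi_1(X)=\pi_1(X_1)/\langle\!\langle\pi_1(S_1)\rangle\!\rangle .
\end{equation}
If $X_1$ and $X_2$ are minimal, then so is $X$, by a theorem of Usher \cite{Usher}.

We will turn Lagrangian tori into symplectic ones as in \cite[Lemma 1.6]{Gompf}. Suppose that the $T_i$ are disjoint Lagrangian tori, and that $\eta$ is a closed $2$-form with non-zero integral on each of them. After adding an exact form supported near the tori, $\eta$ restricts to an area form on each $T_i$. For small $t>0$ the form $\omega+t\eta$ is then symplectic, and so are the $T_i$.

\subsection{Twisted symplectic forms}
Let $M$ be a closed connected $4$-manifold and let $\ell\colon\pi_1(M)\to\Z_2$ be a homomorphism. Let $\widehat M$ be the covering with group $\ker\ell$, so that $\widehat M=M$ if $\ell=0$.

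\begin{definition}
The manifold $M$ is \emph{$\ell$-symplectic} if $\widehat M$ carries a symplectic form, inducing its orientation, which is sent to its negative by the non-trivial deck transformation when $\ell\neq0$. It is \emph{minimal $\ell$-symplectic} if moreover $\widehat M$ is minimal.
\end{definition}

Over a connected open set on which $\ell$ vanishes, the form descends to an ordinary symplectic form, well defined up to sign. Inside such a set we can perturb the form, and we can take the sum with a symplectic manifold $(Z,\omega)$. The result is again $\ell$-symplectic. If $\ell\neq0$, its double cover is the sum of $\widehat M$ with $(Z,\omega)$ and $(Z,-\omega)$. By Usher's theorem, summing with a minimal $Z$ preserves the property of being minimal $\ell$-symplectic.

\begin{lemma}\label{lem:irreducible}
A minimal $\ell$-symplectic manifold $M$ with residually finite fundamental group is irreducible.
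\end{lemma}

\begin{proof}
Minimal symplectic $4$-manifolds with residually finite fundamental group are irreducible \cite{HK}, so $\widehat M$ is irreducible. Suppose that $\ell\neq0$ and $M=A\#B$.

If $\ell$ is non-trivial on both summands, then $\widehat M=\widehat A\#\widehat B\#(S^1\times S^3)$. Thus $\widehat A\#\widehat B$ is a homotopy sphere and $b_2(\widehat M)=0$, which is impossible for a symplectic manifold. So $\ell$ vanishes on one summand, say $B$, and $\widehat M=(\widehat A\#B)\#B$. One of $\widehat A\#B$ and $B$ is a homotopy sphere, and in either case $B$ is.
\end{proof}

\subsection{Lefschetz fibrations}\label{sub:lefschetz}
We refer to \cite[Chapters 8 and 10]{GS}. Fibers are closed and connected, of genus $g\geq2$, and we require all vanishing cycles to be essential. A Lefschetz fibration over $S^2$ admits a symplectic form with symplectic regular fibers. The complement of a regular fiber $F$ has fundamental group $\pi_1(F)$ modulo the vanishing cycles. We call the fibration \emph{full} if this group is trivial. The fiber sum of two Lefschetz fibrations over $S^2$, each having singular fibers, is minimal \cite{Usher}.

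Let $t_1,\dots,t_{2g+1}$ be the right-handed Dehn twists along a standard chain of curves in $F$. These curves normally generate $\pi_1(F)$, and
\begin{equation}\label{eq:chain}
(t_1t_2\cdots t_{2g+1})^{2g+2}=1
\end{equation}
in the mapping class group. Hence $t_1^{-1}$ is a product of right-handed twists along non-separating curves. All such twists are conjugate, and they generate the mapping class group, so every mapping class is a product of them. Consequently, \emph{every oriented $F$-bundle over an oriented circle is the boundary of a Lefschetz fibration over the disc}.

\subsection{Nuclei and knot surgery}\label{sub:knot}
The $K3$ surface contains three disjoint nuclei $N_1,N_2,N_3$. Each $N_i$ is simply connected and is bounded by a homology sphere. It contains a torus $T_i$ of square zero in a cusp neighborhood, and a sphere meeting $T_i$ transversely in one point. There is a symplectic form on $K3$ for which all three tori are symplectic \cite{GM,Gompf}. We fix such a form and set
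\[
R=K3-\operatorname{int}N_1 .
\]
The manifold $R$ is simply connected, has $b_2^+(R)=2$, and contains $N_2$ and $N_3$ (see \cite[Chapters 3 and 7]{GS}).

Let $X$ be a closed $4$-manifold with $b_2^+>1$. Its Seiberg--Witten invariants in dimension zero define an element
\[
\SW_X=\sum_{\mathfrak s}SW_X(\mathfrak s)\,e^{c_1(\mathfrak s)}\in\Z[H^2(X;\Z)/\mathrm{torsion}].
\]
If $X$ is symplectic, the coefficient of the canonical class is $\pm1$, so $\SW_X\neq0$ \cite{Taubes94,Taubes95}. If $T$ is the torus of a nucleus in $X$, and $X_K$ is the result of knot surgery along $T$ with the knot $K$, then
\begin{equation}\label{eq:knot}
\SW_{X_K}=\pm\,\SW_X\cdot\Delta_K(e^{2T}).
\end{equation}
This is due to Fintushel and Stern \cite{FS}; when $X$ is not simply connected it follows from the gluing formulas of \cite{MT,Taubes01}. If $T$ is symplectic and $K$ is a non-trivial fibered knot, then $X_K$ is the symplectic sum of $X$ with $S^1\times S^3_0(K)$ \cite{FS}. The latter manifold is aspherical, hence minimal.

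\subsection{Homeomorphism classification}
We use two classification results.

\begin{theorem}[\cite{Freedman,Boyer}]\label{thm:boyer}
Let $A$ and $B$ be compact, smooth, simply connected $4$-manifolds with the same homology sphere as oriented boundary. If their intersection forms are isomorphic, then the identity of the boundary extends to a homeomorphism $A\to B$.
\end{theorem}

\begin{theorem}[\cite{Kreck}, see also \cite{KPT}]\label{thm:kreck}
Let $M$ and $N$ be closed connected $4$-manifolds whose fundamental groups are identified with $G$, and whose fundamental classes have the same image in $H_4(G;\Z)$. Then there is an orientation-preserving diffeomorphism $M_{p,q}\cong N_{a,b}$ for some $p,q,a,b\geq0$.
\end{theorem}

\section{Building blocks}\label{sec:blocks}

\begin{definition}
A \emph{block} is a closed, simply connected, minimal symplectic $4$-manifold $Z$, together with a symplectic torus $T$ of square zero such that $Z-T$ is simply connected. It is \emph{odd} if $Z-T$ contains a closed oriented surface of odd square. Its \emph{type} is the pair $(\chi_h(Z),c_1^2(Z))$.
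\end{definition}

For example, for $m\geq2$ the elliptic surface $E(m)$, with a regular fiber, is a block of type $(m,0)$.

\begin{lemma}\label{lem:semigroup}
The sum of two blocks along their tori is a block. Types add, and the sum is odd if one of the summands is odd.
\end{lemma}

\begin{proof}
Let $(Z,T)$ and $(Z',T')$ be the blocks. Their sum is simply connected, minimal and symplectic by Section \ref{sub:sums}. As the new torus we take a symplectic parallel copy $T''$ of $T$, inside a product neighborhood $T\times D^2$.

The exterior of $T''$ in the sum consists of $T^2\times P$, where $P$ is a pair of pants, with the simply connected exteriors of $T$ and $T'$ attached to two of its boundary components. These two components generate $\pi_1(T^2\times P)$, so the exterior of $T''$ is simply connected. The remaining claims follow from \eqref{eq:additive} and the definition.
\end{proof}

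\begin{lemma}\label{lem:fibersum}
The fiber sum $Z$ of two full Lefschetz fibrations of the same genus over $S^2$ is a block. It is odd if some vanishing cycle is separating.
\end{lemma}

\begin{proof}
By Section \ref{sub:lefschetz}, $Z$ is a minimal symplectic sum. It is the union of two simply connected pieces and a neck $F\times S^1\times(-\varepsilon,\varepsilon)$, so it is simply connected.

Choose simple closed curves $\gamma,\delta\subset F$ meeting transversely once. The torus $T=\gamma\times S^1\times\{0\}$ is Lagrangian and has square zero. The annulus $\delta\times\{\mathrm{pt}\}\times[-\varepsilon,\varepsilon]$ meets it transversely in one point. The two boundary circles of this annulus bound immersed discs in the two simply connected pieces. We obtain an immersed sphere that meets $T$ exactly once.

It follows that the meridian of $T$ is null-homotopic in $Z-T$, and so $Z-T$ is simply connected. It also follows that $[T]\neq0$ in real homology, so a small perturbation of the form makes $T$ symplectic. Finally, a separating vanishing cycle gives a reducible fiber, whose components have square $-1$ and miss the neck.
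\end{proof}

\subsection{Blocks near the BMY line}
We need the following facts about the Cartwright--Steger surface.

\begin{theorem}[\cite{CS,CKY,KY}]\label{thm:CS}
There is a smooth compact complex ball quotient $S$ with $c_1^2=9$, $e=3$ and $b_1=2$. Its Albanese map $f\colon S\to E$ is a fibration over an elliptic curve whose fibers are stable curves of genus $19$.
\end{theorem}

Thus $f$ is a Lefschetz fibration over a torus, with essential vanishing cycles, and $\sigma(S)=1$. The next proposition is the main step of the paper.

\begin{proposition}\label{prop:periodic}
There are integers $\chi_0$ and $c_0$ such that, for every $n\geq0$, there is an odd block $X_n$ of type $(\chi_0+n,\;c_0+9n)$.
\end{proposition}

\begin{proof}
Choose a non-separating simple closed curve in $E$ that avoids the critical values of $f$, and let $Y\subset S$ be its preimage. Cutting $S$ along $Y$ gives a Lefschetz fibration $W$ over an annulus, with $\partial W=-Y\sqcup Y$. The surface $S$ is recovered by gluing $Y\times[0,1]$ to $W$ along the whole boundary. Since $e(Y)=0$ and $\sigma(Y\times[0,1])=0$, Novikov additivity gives
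\[
e(W)=3,\qquad \sigma(W)=1 .
\]

By Section \ref{sub:lefschetz}, there are Lefschetz fibrations $D_-$ and $D_+$ over the disc with $\partial D_-=Y$ and $\partial D_+=-Y$ as fibered manifolds. We may append any positive relator to the monodromy of $D_+$ without changing its boundary. We append two. The first is \eqref{eq:chain}. The second is $t_d\,w$, where $d$ is an essential separating curve and $w$ is a positive word representing $t_d^{-1}$. From now on $D_-$ and $D_+$ are fixed.

For $n\geq0$, set
\[
V_n=D_-\cup_Y\underbrace{W\cup_Y\dots\cup_Y W}_{n\text{ copies}}\cup_Y D_+ .
\]
All gluing maps preserve the fibrations. The base consists of two discs and $n$ annuli, so $V_n$ is a Lefschetz fibration of genus $19$ over $S^2$. It is full, because its vanishing cycles include a standard chain, and it has a separating vanishing cycle. By additivity again,
\[
e(V_n)=e(V_0)+3n,\qquad \sigma(V_n)=\sigma(V_0)+n .
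\]

Let $X_n$ be the fiber sum of $V_n$ and $V_0$. It is an odd block by Lemma \ref{lem:fibersum}. By \eqref{eq:additive}, we have $e(X_n)=e(X_0)+3n$ and $\sigma(X_n)=\sigma(X_0)+n$. Therefore $\chi_h(X_n)=\chi_h(X_0)+n$ and $c_1^2(X_n)=c_1^2(X_0)+9n$.
\end{proof}

\begin{remark}
The $X_n$ are simply connected Lefschetz fibrations over $S^2$ of fixed genus $19$, whose signatures take every sufficiently large value, and $9\chi_h-c_1^2$ is the same for all of them. Lefschetz fibrations over $S^2$ with positive signature were first constructed by Baykur and Hamada \cite{BHsig}, by a different method.
\end{remark}

\subsection{Filling the region}
The genus $2$ Lefschetz fibration on $\CP\#13\,\CPb$ has monodromy $(t_1t_2t_3t_4t_5^2t_4t_3t_2t_1)^2$, so it is full \cite[Chapter 8]{GS}. Let $H_k$ be the fiber sum of $k$ copies of it. By \eqref{eq:additive}, $e(H_k)=20k-4$ and $\sigma(H_k)=-12k$. So for $k\geq2$, Lemma \ref{lem:fibersum} shows that $H_k$ is a block of type $(2k-1,\,4k-8)$.

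\begin{proposition}\label{prop:fill}
There is a constant $C_1>0$ such that every pair of integers $(\chi,c)$ with $C_1\leq c\leq 9\chi-C_1$ is the type of an odd block.
\end{proposition}

\begin{proof}
Take $C_1=\max\{1,\;c_0+32,\;9\chi_0-c_0+157\}$. For $k=2,\dots,10$ the numbers $4k-8$ lie in $[0,32]$ and represent all residues modulo $9$. So we can write
\[
c=c_0+9n+(4k-8),\qquad 2\leq k\leq10,\quad n\geq0 .
\]
Let $m=\chi-(\chi_0+n)-(2k-1)$. Then
\[
9m=(9\chi-c)-(9\chi_0-c_0)-14k+1\geq157-140+1=18,
\]
so $m\geq2$. By Lemma \ref{lem:semigroup}, the sum of $X_n$, $H_k$ and $E(m)$ is an odd block of type $(\chi,c)$.
\end{proof}

\section{A general theorem}\label{sec:general}

We say that an $\ell$-symplectic manifold $M$ \emph{contains $R$} if the manifold $R$ of Section \ref{sub:knot} is embedded in $M$, preserving orientation, so that $T_2$ and $T_3$ are symplectic. This makes sense because $\ell$ vanishes on the simply connected manifold $R$. The constant in the next statement is the one from Proposition \ref{prop:fill}; it does not depend on $M$.

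\begin{theorem}\label{thm:general}
Let $M$ be a minimal $\ell$-symplectic manifold that contains $R$. Let $p$ and $q$ be integers, with $p$ even and
\[
\frac p2+C_1\leq q\leq 5p-C_1 .
\]
Then there are infinitely many pairwise non-diffeomorphic minimal $\ell$-symplectic manifolds homeomorphic to $M_{p,q}$.
\end{theorem}

\begin{proof}
\textbf{Step (1): the sum.}
Set $\chi=p/2$ and $c=5p-q$. Then $c\geq C_1$ and $9\chi-c=q-p/2\geq C_1$, so there is an odd block $(Z,T)$ of type $(\chi,c)$. Let
\[
X=M\,\#_{T_3=T}\,Z .
\]
This manifold is minimal $\ell$-symplectic. It is obtained from $M$ by replacing $R$ with $R_Z=R\,\#_{T_3=T}\,Z$.

\smallskip
\textbf{Step (2): the homeomorphism type.}
By \eqref{eq:pi1}, $R_Z$ is simply connected. Its boundary is the homology sphere $\partial R$, and its intersection form is odd because $Z$ is an odd block. Since $e(Z)=12\chi-c$ and $\sigma(Z)=c-8\chi$, formula \eqref{eq:additive} gives
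\[
b_2^+(R_Z)=b_2^+(R)+2\chi=b_2^+(R)+p,
\]
\[
b_2^-(R_Z)=b_2^-(R)+10\chi-c=b_2^-(R)+q .
\]
The numbers $p$ and $q$ are positive. So the intersection forms of $R_Z$ and of $R\,\#\,p\,\CP\,\#\,q\,\CPb$ are odd, indefinite and unimodular, with the same rank and signature. Hence they are isomorphic. By Theorem \ref{thm:boyer}, these two manifolds are homeomorphic relative to the boundary. Extending by the identity of $M-R$, we see that $X$ is homeomorphic to $M_{p,q}$.

\smallskip
\textbf{Step (3): knot surgery.}
The nucleus $N_2$ is still contained in $X$, and $T_2$ is still symplectic. For $j\geq1$, let $X^j$ be the result of knot surgery along $T_2$ with the $(2,2j+1)$ torus knot $K_j$. This knot is fibered, so $X^j$ is minimal $\ell$-symplectic by Section \ref{sub:knot}.

The complement of $T_2$ in $N_2$ is simply connected, because $T_2$ has a dual sphere. So the surgered nucleus is simply connected, and it has the same boundary and intersection form as $N_2$. By Theorem \ref{thm:boyer}, $X^j$ is homeomorphic to $X$.

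\smallskip
\textbf{Step (4): distinguishing the manifolds.}
The symplectic manifold $\widehat X$ has $b_2^+>1$, so $\SW_{\widehat X}\neq0$. The cover $\widehat{X^j}$ is obtained from $\widehat X$ by knot surgery along the one or two lifts $T'$ of $T_2$. Each lift lies in a nucleus and represents a class of infinite order. By \eqref{eq:knot},
\[
\SW_{\widehat{X^j}}=\pm\,\SW_{\widehat X}\cdot\prod_{T'}\Delta_{K_j}(e^{2T'}).
\]

The Newton polytope of a product of non-zero Laurent polynomials is the Minkowski sum of the polytopes of the factors. Since $K_j$ has genus $j$ and is fibered, the polytope of $\SW_{\widehat{X^j}}$ contains a lattice translate of the segment from $-2jT'$ to $2jT'$. So it contains at least $4j+1$ lattice points. The number of lattice points is an invariant of the oriented diffeomorphism type. Hence the $\widehat{X^j}$ represent infinitely many oriented diffeomorphism types, and therefore infinitely many unoriented ones.

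A closed manifold has only finitely many connected covers of degree at most $2$. It follows that the $X^j$ represent infinitely many diffeomorphism types as well.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:simply}]
Apply Theorem \ref{thm:general} with $M=K3$, $\ell=0$, $p=a-3$ and $q=b-19$. For $C=C_1+18$, the inequalities \eqref{eq:region} imply the required inequalities for $p$ and $q$. By Freedman's theorem \cite{Freedman}, $M_{p,q}$ is homeomorphic to $a\,\CP\,\#\,b\,\CPb$. Irreducibility follows from Lemma \ref{lem:irreducible}.
\end{proof}

For Theorem \ref{thm:group} we need one suitable manifold $M$ for each group and each parity. We adapt the construction of Gompf \cite{Gompf}. Let $G$ be a finitely presented group. We consider two cases:
\begin{enumerate}
\item[(a)] $\ell\colon G\to\Z_2$ is trivial;
\item[(b)] $G=H\rtimes\Z_2$, and $\ell$ is the projection onto $\Z_2$.
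\end{enumerate}

\begin{lemma}\label{lem:surface}
There are a closed connected surface $\Sigma$ with $e(\Sigma)<0$, an epimorphism $\varphi\colon\pi_1(\Sigma)\to G$ with $\ell\circ\varphi=w_1(\Sigma)$, and two-sided, non-separating, simple closed curves $\gamma_1,\dots,\gamma_r\subset\Sigma$, with $r\geq1$, that normally generate $\ker\varphi$. The number $e(\Sigma)$ is even in case \textup{(a)} and odd in case \textup{(b)}.
\end{lemma}

The curves $\gamma_i$ are allowed to intersect each other.

\begin{proof}
Choose finitely many generators of $G$. Take a $3$-dimensional handlebody with one $1$-handle for each generator, which reverses orientation exactly when $\ell$ is non-zero on that generator. Its boundary has even Euler characteristic, and comes with an epimorphism $\varphi$ onto $G$ such that $\ell\circ\varphi=w_1$. In case (b), take the connected sum with $\RP$, and send the generator of $\pi_1(\RP)$ to an element $z\in G$ with $z^2=1$ and $\ell(z)\neq0$. This makes the Euler characteristic odd and preserves the relation $\ell\circ\varphi=w_1$.

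Since $G$ is finitely presented, $\ker\varphi$ is normally generated by finitely many closed curves in general position. They are two-sided, because $w_1$ vanishes on $\ker\varphi$.

We now take connected sums with tori, and compose $\varphi$ with the map that collapses the new tori. Each time, we add the two standard curves of the new torus to our list. First, add a handle at each self-crossing of a curve, and run one of the two strands over it. This makes the curve simple. Next, run each of the original curves once over a further handle of its own, which makes it non-separating. The collapsing map takes each modified curve to the original one, so the enlarged list normally generates the new kernel. Finally, add more handles to make $e(\Sigma)<0$ and $r\geq1$. None of this changes the parity of $e(\Sigma)$.
\end{proof}

\begin{proposition}\label{prop:seed}
There is a minimal $\ell$-symplectic manifold $M$ that contains $R$, has fundamental group $G$, and whose fundamental class maps to zero in $H_4(G;\Z)$. Moreover, $e(M)+\sigma(M)$ is congruent modulo $4$ to $0$ in case \textup{(a)}, and to $2$ in case \textup{(b)}.
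\end{proposition}

\begin{proof}
Take $\Sigma$ and $\gamma_1,\dots,\gamma_r$ from Lemma \ref{lem:surface}, and let $\Sigma_2$ be the closed oriented surface of genus $2$. Write $\Sigma_2$ as the double of a torus with one boundary component, let $P$ be the interior of one half, and let $\rho$ be the reflection exchanging the halves.

In case (a), set $F=\Sigma$ and $M_0=F\times\Sigma_2$. In case (b), let $F\to\Sigma$ be the orientation cover, with deck transformation $\tau$, and set
\[
M_0=(F\times\Sigma_2)/(\tau,\rho).
\]
The involution $(\tau,\rho)$ is free and preserves orientation. We choose area forms on $F$ and $\Sigma_2$ that change sign under $\tau$ and $\rho$. In both cases $M_0$ is an $\ell$-symplectic $\Sigma_2$-bundle over $\Sigma$, where $\ell$ is pulled back by $\varphi$. It is minimal $\ell$-symplectic, since $F\times\Sigma_2$ is aspherical. Furthermore,
\begin{equation}\label{eq:parity}
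e(M_0)=-2e(\Sigma),\qquad\sigma(M_0)=0 .
\end{equation}

\smallskip
\emph{The surfaces.}
The open set $F\times P$ embeds in $M_0$, and $\ell$ vanishes on it. Each $\gamma_i$ is two-sided, so it lifts to a simple closed curve $\tilde\gamma_i\subset F$. Some closed curve in $\Sigma$ meets $\gamma_i$ transversely once, and its preimage meets $\tilde\gamma_i$ once. Thus $[\tilde\gamma_i]\neq0$ in $H_1(F;\R)$. Let $\alpha_1,\dots,\alpha_r$ be disjoint parallel copies of a non-separating curve in $P$. Then
\[
S_i=\tilde\gamma_i\times\alpha_i\subset F\times P,\qquad i=1,\dots,r,
\]
are disjoint Lagrangian tori of square zero.

Choose a closed $1$-form $\xi$ on $F$ with non-zero integral on every $\tilde\gamma_i$, and a closed, compactly supported $1$-form $\zeta$ on $P$ with non-zero integral on the $\alpha_i$. Using $\xi\wedge\zeta$ as in Section \ref{sub:sums}, we perturb the form inside $F\times P$ so that all the $S_i$ become symplectic. Let $S_0$ be the fiber of $M_0\to\Sigma$ over a point outside $\bigcup\gamma_i$. It is a symplectic surface of genus $2$ and square zero, disjoint from the tori, and $\ell$ vanishes on it.

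\smallskip
\emph{The sums.}
Along $S_0$ we sum with $H_2$, using a regular fiber of its genus $2$ Lefschetz fibration and a form for which this fiber is symplectic. Along each $S_i$ with $i\geq1$ we sum with a copy of $K3$, using the torus $T_1$. Call the result $M$. It is minimal $\ell$-symplectic, and it contains $R$ because $r\geq1$.

All the pieces that we glued in are simply connected. By \eqref{eq:pi1} and the exact sequence of the bundle,
\[
\pi_1(M)=\pi_1(M_0)/\langle\!\langle\pi_1(S_0),\dots,\pi_1(S_r)\rangle\!\rangle
=\pi_1(\Sigma)/\langle\!\langle\gamma_1,\dots,\gamma_r\rangle\!\rangle=G .
\]
The manifolds $H_2$ and $K3$ have $e+\sigma\equiv0\pmod 4$. By \eqref{eq:additive} and \eqref{eq:parity}, we get $e(M)+\sigma(M)\equiv-2e(\Sigma)\pmod4$, which is the claimed value.

\smallskip
\emph{The fundamental class.}
Let $Q$ be the $2$-complex obtained from $\Sigma$ by attaching a disc along each $\gamma_i$, so that $\pi_1(Q)=G$. Restrict the projection $M_0\to\Sigma\subset Q$ to the exterior of the surfaces $S_i$. It sends $\partial\nu S_0$ into a disc. For $i\geq1$, it sends $\partial\nu S_i$ into the union of an annular neighborhood of $\gamma_i$ with the attached disc. These sets are contractible, so the map extends over the pieces that we glued in.

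The resulting map $M\to Q$ induces the above isomorphism of fundamental groups. So the classifying map of $M$ factors through a $2$-complex, and $[M]$ maps to zero in $H_4(G;\Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
Let $M$ be given by Proposition \ref{prop:seed}, in case (a) for part (1) and in case (b) for part (2). By Theorem \ref{thm:kreck}, there is an orientation-preserving diffeomorphism $M_{p_0,q_0}\cong N_{a_0,b_0}$ for some $p_0,q_0,a_0,b_0\geq0$. Given $a$ and $b$, set
\[
p=a-a_0+p_0,\qquad q=b-b_0+q_0 .
\]
The inequalities \eqref{eq:region} imply $a\geq 4C/9$ and $b\geq C$. So, if $C$ is large enough in terms of $C_1,p_0,q_0,a_0,b_0$, then $a\geq a_0$, $b\geq b_0$ and $\frac p2+C_1\leq q\leq5p-C_1$. In particular $N_{a,b}\cong M_{p,q}$.

It remains to check that $p$ is even. We have
\[
e(M)+\sigma(M)+2p=(e+\sigma)(N_{a,b})=2\bigl(1-b_1+b_2^+\bigr)(N_{a,b}).
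\]
Modulo $4$, the right-hand side is $0$ in part (1) and $2$ in part (2). By Proposition \ref{prop:seed}, so is $e(M)+\sigma(M)$. Hence $p$ is even, and Theorem \ref{thm:general} gives the required infinite families. The last assertion is Lemma \ref{lem:irreducible}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dihedral}]
The group $D_\infty=\Z\rtimes\Z_2=\Z_2*\Z_2$ is residually finite, and $H_4(D_\infty;\Z)=0$. So both parts of Theorem \ref{thm:group} apply to $N$ and to its orientation reverse $\overline N$. Let $C'>0$ be a constant that works for both manifolds, and take $C=10C'$.

Suppose that $a\leq5b-C$ and $b\leq5a-C$. Then $a,b\geq2C'$. If $b\geq a$, we have $b\geq\frac a2+C'$, and Theorem \ref{thm:group} applies to $N_{a,b}$. If $a\geq b$, it applies in the same way to $\overline N_{b,a}$, which is $N_{a,b}$ with the opposite orientation.
\end{proof}

\end{document}
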